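\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Bb}{\overline B}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\Arm}{\operatorname{Arm}}
\newcommand{\Piv}{\operatorname{Piv}}
\newcommand{\Thin}{\operatorname{Thin}}

\begin{document}
\title{Brownian loop percolation in $\R^3$ has a phase transition of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

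\begin{abstract}
We study percolation of the Brownian loops of diameter at least $1$ in a loop soup on $\R^3$, the continuum counterpart of loop percolation on $\Z^3$. We prove that the phase transition is of infinite order. The percolation probability at intensity $\alpha_c+\delta$ vanishes faster than every power of $\delta$, and so does the critical killing rate. If the loops of diameter larger than $R$ are removed, the threshold exceeds $\alpha_c$ by $R^{-o(1)}$. The reason is an exact critical exponent: in the soup without cutoff, the two-arm exponent is at least $3$ at every intensity and equals $3$ at $\alpha_c$. We also prove that the critical soup without cutoff has no unbounded cluster and that its one-arm probability decays polynomially, which answers a question left open by Y.~Gao.
\end{abstract}

\section{Introduction}

Loop percolation concerns the clusters of a Poisson ensemble of Markovian loops. On graphs it goes back to Y.~Le Jan and S.~Lemaire \cite{LJL}, and its phase transition on $\Z^d$, $d\ge3$, was established by Y.~Chang and A.~Sapozhnikov \cite{CS}. Chang \cite{Chang} proved that the thresholds of the models without long loops decrease strictly to the critical intensity. He deduced that the critical killing rate is positive in the whole supercritical phase. These results do not say how long the loops must be, or how dense the infinite cluster is, just above the critical point. We take up these questions for Brownian loops in $\R^3$, the only dimension above two in which such loops meet. The percolation theory of this model was developed by A.~Jego and T.~Lupu \cite{JL}, Z.~Cai and J.~Ding \cite{CD}, and Y.~Gao \cite{Gao}.

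The Brownian loop measure \cite{LW} is the measure on unrooted loops induced by
\begin{equation}\label{eq:mu}
\mu=\int_{\R^3}dx\int_0^\infty\frac{dt}{t}\,(2\pi t)^{-3/2}\,P^t_{x,x},
\end{equation}
where $P^t_{x,x}$ is the law of the Brownian bridge of duration $t$. It is invariant under translations and Brownian scaling. Let $\Lc_\alpha$ be a Poisson process of intensity $\alpha\mu$. Two loops are in the same cluster if a finite chain of intersecting loops joins them. Let $\Lc_\alpha^{\ge1}$ consist of the loops of diameter at least $1$. This cutoff plays the role of the lattice spacing. Set
\[
\theta(\alpha)=\Pb[\text{an unbounded cluster of }\Lc^{\ge1}_\alpha\text{ meets the unit ball}],\qquad \alpha_c=\inf\{\alpha:\theta(\alpha)>0\}.
\]
As in \cite{Chang}, we suppress large loops in two ways. Let $\alpha_c^{(R)}$ be the threshold for the loops with diameter in $[1,R]$. Next, keep each loop $\ell\in\Lc_\alpha^{\ge1}$ independently with probability $e^{-\kappa|\ell|}$, where $|\ell|$ is its duration. Let $\kappa_c(\alpha)$ be the supremum of the $\kappa\ge0$ for which the remaining loops percolate, with $\sup\emptyset=0$.

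Jego and Lupu \cite{JL} proved that $0<\alpha_c<\infty$, that $\theta(\alpha_c)=0$, and that $\alpha_c^{(R)}$ decreases strictly to $\alpha_c$. Gao \cite{Gao} proved that $\alpha_c$ is also the threshold of the full soup $\Lc_\alpha$. To our knowledge, no power law near $\alpha_c$ had been proved or excluded. Our main result excludes them.

\begin{theorem}\label{thm:order}
\begin{itemize}
\item[i)] $\alpha_c^{(R)}-\alpha_c=R^{-o(1)}$ as $R\to\infty$.
\item[ii)] For every $k$, $\theta(\alpha_c+\delta)=O(\delta^k)$ as $\delta\downarrow0$.
\item[iii)] For every $k$, $\kappa_c(\alpha_c+\delta)=O(\delta^k)$ as $\delta\downarrow0$.
\end{itemize}
\end{theorem}

Part i) says that the size of the loops needed to percolate at $\alpha_c+\delta$, a natural correlation length, grows faster than every power of $1/\delta$. Part ii) contrasts with Bernoulli percolation, where $\theta(p)\ge c(p-p_c)$ \cite{AB}. In the usual notation, $\nu=\beta=\infty$, as in a transition of Berezinskii--Kosterlitz--Thouless type.

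The proof requires two results on the critical soup without cutoff. Whether its one-arm probability tends to $0$ is stated as open in \cite[Section 1.1]{Gao}.

\begin{theorem}\label{thm:crit}
There are $c>0$ and $C<\infty$ such that, for all $R\ge1$, the probability that a cluster of $\Lc_{\alpha_c}$ meets both the unit ball and the sphere of radius $R$ is at most $CR^{-c}$. In particular, $\Lc_{\alpha_c}$ has no unbounded cluster.
\end{theorem}

\begin{remark}
By \cite[Theorem 1.1]{Gao}, whenever the one-arm probability tends to $0$, the closure of every cluster has Hausdorff dimension $3-\xi(\alpha)\in(2,3)$, where $\xi(\alpha)$ is the one-arm exponent. Theorem~\ref{thm:crit} shows that this applies at $\alpha_c$.
\end{remark}

Form clusters of $\Lc_\alpha$ by counting only the intersections that lie in the annulus $\{s<|x|<1\}$. Let $\pi_\alpha(s)$ be the probability that two distinct such clusters cross the annulus.

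\begin{theorem}\label{thm:arm}
As $s\downarrow0$,
\begin{itemize}
\item[i)] $\pi_\alpha(s)\le s^{3-o(1)}$ for every $\alpha>0$,
\item[ii)] $\pi_{\alpha_c}(s)=s^{3+o(1)}$.
\end{itemize}
\end{theorem}

Here is the idea of the proofs. Macroscopic loops in the same cluster are joined by a finite chain, so very small balls are not pivotal. If the two-arm exponent were below $3$, a second moment argument would produce such balls with probability bounded from below. This gives Theorem~\ref{thm:arm} i). Consequently a local perturbation of the soup is amplified only by a factor $\rho^{o(1)}$ at scale $\rho$, which gives Theorem~\ref{thm:order}. If the critical exponent were above $3$, the perturbation would not be amplified at all, and there would be no percolation slightly above $\alpha_c$.

A difficulty stressed in \cite{JL} is that a crossing cluster might be so close to a line that Brownian loops avoid it. Gao \cite{Gao} obtained capacity estimates at intensities where the one-arm probability decays. We need one before this decay is known. Proposition~\ref{prop:thin} gives it for all crossing clusters and all intensities. The growth of capacity through loops of intermediate sizes, on which it rests, is the mechanism behind \cite[Theorem 1.5]{CS}. We control this growth with an exploration martingale in the spirit of \cite{AKN}.

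We close with some related work. In the plane, Sheffield and Werner \cite{SW} describe the soup up to and including its critical intensity by conformal loop ensembles. The exponent corresponding to Theorem~\ref{thm:arm} ii) is the four-arm exponent of $\mathrm{CLE}_4$, which equals $2$; see \cite{GNQ}. Our proof uses no exact solution. Critical behaviour of the complement of a scale-invariant soup was studied in \cite{BC}. Transitions of infinite order are known for percolation on hierarchical networks \cite{BHN}, and physicists explain such transitions by the merging of two fixed points \cite{KLSS}. Controlling a near-critical model by critical arm events is an idea of Kesten \cite{Kesten}. We do not determine the form of the essential singularity. We also use exact scale invariance, and we make no claim about the order of the transition on $\Z^3$.

\emph{Organization of the paper}: Sections 2 and 3 contain notation and estimates on loops. Section 4 treats the capacity of crossing clusters. Theorem~\ref{thm:arm} i) is proved in Section 5 and Theorem~\ref{thm:crit} in Section 6. Theorems~\ref{thm:order} and \ref{thm:arm} ii) are proved in Section 7. The only result on loop clusters that the proofs take from the literature is $0<\alpha_c<\infty$ \cite[Theorem 1.2]{JL}.

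\section{Definition and notation}

We identify a loop with its range. The definitions of chains, clusters and the events below apply to any countable family of compact sets.
\begin{itemize}
\item $B(x,r)$ and $\Bb(x,r)$ are the open and closed Euclidean balls. We omit $x$ if $x=0$.
\item $\Capa$ is the Newtonian capacity, normalized by $\Capa(\Bb(r))=r$. It is subadditive, and the capacity of a set is at most its diameter.
\item A \emph{chain} is a sequence $\ell_0,\dots,\ell_n$, $n\ge0$, together with \emph{sites} $y_i\in\ell_{i-1}\cap\ell_i$.
\item For $S\subset\R^3$, two loops are in the same \emph{$S$-cluster} if they are joined by a chain with all sites in $S$. In geometric statements, a chain or cluster stands for the union of its loops.
\item Let $D$ be a closed ball inside an open ball $B$. A set \emph{crosses} $(D,B)$ if it meets $D$ and is not contained in $B$. We abbreviate $(\Bb(z,w),B(z,2w))$ to $(z,w)$.
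\item $\Arm(D,B)$ is the event that two distinct $(B\setminus D)$-clusters cross $(D,B)$. Thus $\pi(s)=\pi_\alpha(s)=\Pb[\Arm(\Bb(s),B(1))]$. We set $\pi(s)=1$ for $s\ge1$.
\item $\Piv(D,B)$ is the event that two loops not contained in $B$ are in the same $B$-cluster but in different $(B\setminus D)$-clusters. We set $p(s)=\Pb[\Piv(\Bb(s),B(1))]$.
\item Constants $c,C$ may depend on $\alpha$ and on fixed exponents such as $\epsilon,\eta,m$. Other dependence is indicated.
\end{itemize}
We use three elementary facts.
\begin{itemize}
\item[(F1)] A $B$-cluster contained in $B$ is a cluster.
\item[(F2)] A chain crossing $(D,B)$ has a subchain that crosses $(D,B)$, has its sites in $B\setminus D$, and consists of loops meeting the closure of $B\setminus D$. So if $S\supset B\setminus D$, every crossing $S$-cluster contains a crossing $(B\setminus D)$-cluster.
\item[(F3)] If $D\subset D'\subset B'\subset B$, then $\Piv(D,B)\subset\Arm(D,B)\subset\Arm(D',B')$ and $\Piv(D,B)\subset\Piv(D,B')$.
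\end{itemize}
For (F2), follow the chain inwards to the first loop meeting $D$, and start from the last loop up to that point which is not contained in $B$. For the last inclusion in (F3), cut the connecting chain at the loops not contained in $B'$. The two ends of some segment lie in different $(B\setminus D)$-clusters. The sites of that segment lie in $B'$, because they belong to an intermediate loop or, if there is none, to $D$.

\section{Estimates on the loop measure}

Let $U$ be a union of one or two open balls with disjoint closures, and let $F$ be the union of smaller concentric closed balls. Cut a loop that meets $F$ and leaves $U$ at its successive hitting times of $F$ and $\partial U$. This gives $k\ge1$ \emph{inner pieces}, from $a_i\in\partial F$ to $b_i\in\partial U$, and $k$ \emph{outer pieces}, from $b_i$ to $a_{i+1}$, where $a_{k+1}=a_1$. Let $H$ be the exit density from $U$ and $H'$ the hitting density of $F$. On these loops, $\mu$ is obtained by choosing $k$ and the endpoints with weight
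\begin{equation}\label{eq:dec}
\frac1k\prod_{i=1}^kH(a_i,b_i)H'(b_i,a_{i+1})\,da_i\,db_i,
\end{equation}
and then taking the pieces to be independent Brownian paths conditioned on their endpoints. This is the usual excursion decomposition; see \cite[Section 2.3]{CS} for the lattice version. To derive it, replace $1/t$ in \eqref{eq:mu} by $1/(k\tau)$ if the root lies in an inner piece of duration $\tau$, and by $0$ otherwise. The unrooted measure is unchanged. Then apply the strong Markov property at the cutting times and integrate over the root.

\begin{lemma}\label{lem:mu}
\begin{itemize}
\item[a)] For $F=\Bb(r)$, $U=B(R)$ and $R\ge3r/2$, the loops with $k$ inner pieces have measure at most $C(r/R)^k$. Consequently, for $r\le R$, the loops of diameter at least $r$ meeting $\Bb(R)$ have measure at most $C(R/r)^3$.
\item[b)] For $F=\Bb(2)$ and $U=B(4)$, let $\gamma$ be an inner piece. The laws of $\gamma\cap\Bb(1)$ for any two choices of endpoints are within a constant factor of each other.
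\item[c)] There is $c_0\in(0,1]$ with the following property. For compact $S_1,S_2\subset\Bb(1)$, the loops contained in $B(5)$ that meet $S_1$ and $S_2$, and have diameter at least $1$ and capacity at least $c_0$, have measure at least $c\Capa(S_1)\Capa(S_2)$.
\item[d)] The loops $\ell$ that cross $(\Bb(2),B(3))$ and satisfy $\Capa(\ell\cap\Bb(3))<v$ have measure at most $Ce^{-c/v}$.
\item[e)] Almost surely, two loops of $\Lc_\alpha$ that meet in an open set meet in at least two of its points.
\end{itemize}
\end{lemma}

\begin{proof}
a) Use \eqref{eq:dec} with $\int H'(b,a)\,da=r/R$ and $H'\le C/(rR)$. The second statement follows by covering.

b) Let $\tau$ be the exit time from $B(4)$. Let $\sigma_0=0$, and let $\sigma_j$ be the first visit to $\partial B(2)$ following a visit to $\Bb(1)$ after $\sigma_{j-1}$. For $f\ge0$,
\[
E_a[f(\gamma\cap\Bb(1));\gamma_\tau\in db]=\sum_{j\ge0}E_a\big[f(\gamma[0,\sigma_j]\cap\Bb(1))\,h(\gamma_{\sigma_j},b);\sigma_j<\tau\big]\,db,
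\]
where $h$ is the Poisson kernel of $B(4)\setminus\Bb(1)$. Both $h$ and $H$ are bounded above and below on $\partial B(2)\times\partial B(4)$, which handles the dependence on $b$. The left side is harmonic in $a\in B(4)\setminus\Bb(1)$, so Harnack's inequality handles the dependence on $a$.

c) By b) and the equilibrium measure formula for hitting probabilities, an inner piece hits $S_i$ with probability at least $c\Capa(S_i)$. Take $k=2$ in \eqref{eq:dec}, and require that the $i$-th inner piece hit $S_i$. Require also that the outer pieces stay in $B(5)$ and have capacity at least $c_0$. This last requirement has positive weight for small $c_0$, since a Brownian path in $\R^3$ has positive capacity.

d) Take $F=\Bb(2)$ and $U=B(3)$. Until it has moved a distance $1/2$, an inner piece has bounded density with respect to Wiener measure. This portion contains $n$ successive increments, each run to distance $1/(2n)$. Under Wiener measure they are independent, and each has capacity at least $c/n$ with probability at least $1/2$. Take $n$ of order $1/v$ and use a).

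e) The irregular points of a compact set are polar, and so are single points \cite{PS}. So a Brownian path that hits a fixed compact set hits infinitely many of its points. Apply this to the part of one loop in a closed rational ball, using the Mecke formula and the local absolute continuity of bridges.
\end{proof}

Large loops make events in disjoint regions dependent. The next definition isolates the events for which this does little harm.

\begin{defn}
A property $E$ of countable families of compact sets is \emph{reducible} in an open ball $B$ if the following hold.
\begin{itemize}
\item[(R1)] It depends only on the members meeting $B$, through their traces on $B$ and on whether they are contained in $B$.
\item[(R2)] Let a family have property $E$, and let $\mathcal Y$ be a finite set of members not contained in $B$. For each $\ell\in\mathcal Y$, let finitely many compact pieces of $\ell$ be given, which cover $\ell\cap B$ and none of which is contained in $B$. Then $E$ still holds after we delete $\mathcal Y$ and add a suitable set of at most two pieces.
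\end{itemize}
\end{defn}

The event $\Piv(D,B)$ is reducible in $B$. Indeed, a shortest chain witnessing it has all its intermediate members inside $B$. If an end member lies in $\mathcal Y$, keep a piece of it containing the adjacent site. Deleting members or replacing them by subsets cannot create connections.

\begin{lemma}\label{lem:decouple}
Let $I=\{1\}$, or let $I=\{1,2\}$ and $|x_1-x_2|>8r$. For $i\in I$, let $E_i$ be reducible in $B(x_i,r)$. Let $T$ be the sure event, or an event $\Arm(D,B)$ such that the interior of $D$ contains each $\Bb(x_i,4r)$. Then, for $\epsilon\in(0,1)$,
\[
\Pb\Big[T\cap\bigcap_{i\in I}E_i\Big]\le C\,\Pb[T]^{1-\epsilon}\prod_{i\in I}\Pb[E_i].
\]
Each $E_i$ may also depend on an auxiliary variable, provided these variables are independent of each other and of the soup.
\end{lemma}

\begin{proof}
Condition on the auxiliary variables; they can be integrated out at the end. Use \eqref{eq:dec} with $F=\bigcup\Bb(x_i,2r)$ and $U=\bigcup B(x_i,4r)$. Let $\mathcal F$ be generated by the outer pieces, grouped by loop in cyclic order, and by the loops that miss $F$ and leave $U$. The event $T$ is $\mathcal F$-measurable, and so is the number $Z_i$ of inner pieces in the $i$-th ball. Given $\mathcal F$, the inner pieces and the soups inside the balls of $U$ are independent.

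For $k\le2$, let $q_{i,k}$ be the supremum, over the endpoints, of the probability that $E_i$ holds for the soup in $B(x_i,4r)$ together with $k$ inner pieces. With probability at least $c$, exactly $k$ loops cross $(\Bb(x_i,2r),B(x_i,4r))$ and each has one inner piece in this ball. By (R1) and Lemma~\ref{lem:mu} b), it follows that $q_{i,k}\le C\Pb[E_i]$. By (R2) and a union bound over the choice of pieces,
\[
\Pb\Big[\bigcap_i E_i\,\Big|\,\mathcal F\Big]\le C\prod_i(1+Z_i)^2\,\Pb[E_i].
\]
By Lemma~\ref{lem:mu} a), all moments of $Z_i$ are finite and independent of $r$. H\"older's inequality concludes the proof.
\end{proof}

\section{Geometry of crossing clusters}

\emph{In this section and the next, $\alpha>0$ is arbitrary.} Let $\Thin(z,w,v)$ be the event that, among the loops contained in $B(z,3w)$, some cluster crosses $(z,w)$ and contains no loop of capacity at least $vw$.

\begin{proposition}\label{prop:thin}
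For every $m$, $\Pb[\Thin(z,w,v)]=O(v^m)$ as $v\downarrow0$.
\end{proposition}

We will use it in the following form.

\begin{corollary}\label{cor:anchor}
Outside an event of probability $O(v^m)$, every chain crossing $(z,w)$ has a loop whose $B(z,3w)$-cluster contains a loop $\ell$ with $\Capa(\ell\cap\Bb(z,3w))\ge vw$.
\end{corollary}

\begin{proof}
Take the subchain given by (F2). If one of its loops leaves $B(z,3w)$, apply Lemma~\ref{lem:mu} d). Otherwise apply Proposition~\ref{prop:thin}.
\end{proof}

Put $\Lambda=6/c_0$. The key step says that a loop of capacity $v$ leads to a loop of capacity $Kv$ with probability much larger than $1/K$, and that this chance is available in each region the cluster visits.

\begin{lemma}\label{lem:growth}
There is $\gamma>0$ such that the following holds for $K=\Lambda^J$ large and $v=K^{-2}$. Let $\mathcal Z$ be a set of points such that the balls $B(z,4)$, $z\in\mathcal Z$, are disjoint and contained in $B(3K)$. Fix a compact set $\ell_0$. Let $\mathcal C$ be the set of loops of $\Lc_\alpha$ joined to $\ell_0$ by chains of loops contained in $B(3K)$. Let $N$ count the $z\in\mathcal Z$ such that $\mathcal C$ has a loop of capacity at least $v$ contained in $B(z,3)$. Then
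\[
\Pb[N\ge n,\ \mathcal C\text{ has no loop of capacity at least }Kv]\le\exp(-cnK^{\gamma-1}).
\]
\end{lemma}

We first deduce the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
It suffices to treat $m\ge7$ and $v=K^{-2}$ with $K=\Lambda^J$ large. Let $\Thin_\epsilon(z,w)$ be the event that $\Thin(z,w,v)$ occurs and the cluster in question contains a crossing chain of loops of diameter at least $\epsilon$. Call its probability $q(w)$. We claim that
\begin{equation}\label{eq:thinrec}
q(Kw)\le CK^6q(w)^2+\psi(K),
\end{equation}
where $\psi$ decays faster than every power and does not depend on $\epsilon$ or $w$. Since $q(w)=0$ for $w<\epsilon/6$, this gives $q(w)\le K^{-m}$ for all $w$, once $K$ is large in terms of $m$ and $\alpha$. Letting $\epsilon\downarrow0$ proves the proposition, as $m$ is arbitrary.

To prove \eqref{eq:thinrec}, take $w=1$ by scaling. We discard two events. The first is that some loop of diameter at least $1$ meeting $B(3K)$ has capacity less than $Kv=1/K$. By Lemma~\ref{lem:mu} d) and covering, it has probability at most $CK^3e^{-cK}$. The second is that $\Thin_\epsilon(z,1)$ occurs for two points $z\in\Z^3\cap B(3K)$ at distance at least $6$. By independence, it has probability at most $CK^6q(1)^2$.

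Suppose that $\Thin_\epsilon(0,K)$ occurs and the discarded events do not. All loops of the witnessing cluster then have diameter less than $1$. The crossing chain meets each sphere of radius $K+20i<2K$, $i\ge1$. For each of these spheres, choose $z_i\in\Z^3$ within distance $1$ of such a meeting point. By (F2), a subchain contained in $B(z_i,3)$ crosses $(z_i,1)$. So for all $i$ but at most one, the cluster has a loop of capacity at least $v$ in $B(z_i,3)$. At least $cK$ of these $z_i$ lie in one residue class modulo $20$.

Take one of these loops as $\ell_0$. By Lemma~\ref{lem:mu} a), the loops of capacity at least $v$ in $B(3K)$ have measure at most $CK^9$. The Mecke formula and Lemma~\ref{lem:growth}, applied to each residue class in $B(2K+1)$, bound the remaining probability by $CK^9e^{-cK^\gamma}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
We may delete the loops of diameter less than $\epsilon'<v$ and let $\epsilon'\downarrow0$ at the end. Then $B(3K)$ contains finitely many loops. For $z\in\mathcal Z$ and $0\le j\le J$, define the class
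\[
\mathcal A(z,j)=\{\ell\subset B(z,3+20\Lambda^jv/c_0):\ \Lambda^jv\le\Capa(\ell)<\Lambda^{j+1}v\}.
\]
For large $K$ these loops lie in $B(z,4)$, so the classes are disjoint. There is $c_1>0$ such that
\begin{equation}\label{eq:hit}
\alpha\mu(\ell'\in\mathcal A(z,j):\ell'\cap\ell\ne\emptyset)\ge c_1\Lambda^{i-j}\qquad\text{for }\ell\in\mathcal A(z,i),\ i<j\le J.
\end{equation}
To see this, let $r=\Lambda^jv/c_0$ and cover $\ell$ by balls $\Bb(y,r)$ with $y\in r\Z^3$. Apply Lemma~\ref{lem:mu} c) in each ball, with $S_1=\ell\cap\Bb(y,r)$ and $S_2=\Bb(y,r)$. This gives measure at least $c\Capa(S_1)/r$ of loops that meet $\ell$, lie within $10r$ of it, and have capacity in $[c_0r,5r]$. All of them belong to $\mathcal A(z,j)$, and each is counted a bounded number of times. Subadditivity gives \eqref{eq:hit}.

Choose an integer $l\ge2$ with $c_1l\ge10$, and $\gamma\in(0,1/2]$ with $\Lambda^{-\gamma l}\ge1/2$. Give the class $\mathcal A(z,j)$ the weight $t_j$, where
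\[
t_j=l^{-1}\Lambda^{-(1-\gamma)(J-j)}\quad(j<J),\qquad t_J=1.
\]
Explore $\mathcal C$ from $\ell_0$. At each step, take a discovered loop that has not been treated, and reveal all unrevealed loops in $B(3K)$ that meet it. Given the past, these form a Poisson process on the newly examined set of loops.

Define a process $M$, starting from $1$, as follows. Consider a class of weight $t$ in which no loop has yet been found, and let $\Delta$ be the $\alpha\mu$-measure of its newly examined part. Multiply $M$ by $1-t$ if a loop of this class is found at this step, and by $e^{t\Delta}$ if not. Do this for every such class. The factors are conditionally independent. By concavity of $x\mapsto1-e^{-x}$, each has mean
\[
e^{-(1-t)\Delta}+(1-t)(1-e^{-\Delta})\le1.
\]
Hence the final value of $M$ has expectation at most $1$.

Suppose that $\mathcal C$ has no loop of capacity at least $Kv$. A point $z$ with no class represented in $\mathcal C$ contributes a factor at least $1$. Every $z$ counted by $N$ has a represented class. For a point with a represented class, let $i<J$ be the largest such index. By \eqref{eq:hit} and $1-t_j\ge e^{-2t_j}$ for $j<J$, the logarithm of its contribution is at least
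\[
c_1\sum_{j>i}t_j\Lambda^{i-j}-2\sum_{j\le i}t_j\ \ge\ c_1t_i\Big(\sum_{i<j<J}\Lambda^{-\gamma(j-i)}+l\Lambda^{-\gamma(J-i)}\Big)-4t_i.
\]
The expression in parentheses is at least $l/2$: use the sum if $J-i>l$, and the last term otherwise. So the logarithm is at least $t_i\ge t_0=K^{\gamma-1}/l$. Thus $M\ge e^{Nt_0}$, and Markov's inequality applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:arm} i)}

We need two lemmas. The first turns two arms into a pivotal ball. The second says that very small balls are not pivotal.

\begin{lemma}\label{lem:convert}
For $\epsilon\in(0,1)$ and $s<1/100$, we have $\pi(s)\le Cs^{-2\epsilon}p(50s)^{1-\epsilon}+Cs^4$.
\end{lemma}

\begin{lemma}\label{lem:nopiv}
Almost surely, for all small enough $s$, there is no $x\in B(1/4)$ such that $\Piv(\Bb(x,s),B(1))$ occurs.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:arm} i)]
Let $\zeta=\liminf_{s\downarrow0}\log\pi(s)/\log s$, and suppose that $\zeta<3$. By Lemma~\ref{lem:convert} and $p\le\pi$, the same lower limit for $p$ equals $\zeta$. Fix a small $\epsilon>0$. Then $\pi(t)\le Ct^{\zeta-\epsilon}$ for $t\le2$, while $t^{-\zeta-\epsilon}p(t)$ is unbounded as $t\downarrow0$. So there are arbitrarily small $s$ such that
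\begin{equation}\label{eq:record}
p(s)\ge s^{\zeta+\epsilon}\qquad\text{and}\qquad p(t)\le2(t/s)^{\zeta+\epsilon}p(s)\quad\text{for all }t\in[s,1).
\end{equation}
For such $s$, let $N$ count the $x\in s\Z^3\cap B(1/4)$ for which $E_x=\Piv(\Bb(x,2s),B(1))$ occurs. Since $B(1)\subset B(x,2)$, (F3) gives $\Pb[E_x]\ge p(s)$. Hence $\E N\ge cs^{-3}p(s)$, which tends to infinity if $\zeta+\epsilon<3$.

Let $\rho=|x-x'|\ge100s$. By (F3), $E_x\cap E_{x'}$ implies $\Piv(\Bb(y,2s),B(y,\rho/10))$ for both $y=x$ and $y=x'$. If $\rho<1/4$, it also implies $\Arm(\Bb(x,2\rho),B(x,1/2))$. Lemma~\ref{lem:decouple} and \eqref{eq:record} give
\[
\Pb[E_x\cap E_{x'}]\le C\pi(4\rho)^{1-\epsilon}p(20s/\rho)^2\le C\rho^{-a}p(s)^2,\qquad a=2(\zeta+\epsilon)-(\zeta-\epsilon)(1-\epsilon).
\]
For small $\epsilon$ we have $a<3$. Summing over pairs, and bounding the pairs with $\rho<100s$ by $C\E N$, we get
\[
\E N^2\le C\E N+Cs^{-6}p(s)^2\le C(\E N)^2.
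\]
So $\Pb[N>0]\ge c$ along a sequence $s\downarrow0$. This contradicts Lemma~\ref{lem:nopiv}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:convert}]
Apply Corollary~\ref{cor:anchor} with $w=s$ and $v=s^\epsilon$ at all $z\in s\Z^3$ with $5s<|z|<7s$. The exceptional event has probability $O(s^4)$. Each ball $B(z,3s)$ lies in $B(10s)\setminus\Bb(s)$, and every chain crossing $(\Bb(s),B(1))$ crosses some $(z,s)$. So on $\Arm(\Bb(s),B(1))$, outside the exceptional event, each of the two clusters contains a loop $\ell$ with $\Capa(\ell\cap\Bb(10s))\ge s^{1+\epsilon}$.

Let $\mathcal A$ be the set of loops in $B(50s)$ of diameter at least $s$. By Lemma~\ref{lem:mu} c), the loops of $\mathcal A$ meeting both clusters have measure at least $cs^{2\epsilon}$. Adding any one of them produces $\Piv(\Bb(50s),B(1))$. The number $X$ of loops of the soup in $\mathcal A$ is Poisson with bounded mean. The Mecke formula and H\"older's inequality yield
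\[
cs^{2\epsilon}(\pi(s)-Cs^4)\le\E[X;\Piv(\Bb(50s),B(1))]\le Cp(50s)^{1-\epsilon}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nopiv}]
Let $w=1/20$, and consider the $z\in w\Z^3$ within distance $w$ of $\partial B(2/3)$. The balls $\Bb(z,3w)$ lie in $B(1)\setminus\Bb(1/3)$. Almost surely, the conclusion of Corollary~\ref{cor:anchor} holds at all these $z$ for some $v>0$. Let $\mathcal Y$ be the finite set of loops of diameter at least $vw$ that meet $B(1)$.

For each pair in $\mathcal Y$ lying in the same $B(1)$-cluster, fix a connecting chain. By Lemma~\ref{lem:mu} e), each of its sites can be chosen in two different ways in $B(1)$. So for small $s$, all these pairs remain in the same $(B(1)\setminus D)$-cluster, for every closed ball $D$ of radius $s$.

Now let $D=\Bb(x,s)$ with $x\in B(1/4)$ and $s<1/12$. On $\Piv(D,B(1))$, two distinct $(B(1)\setminus D)$-clusters cross $(D,B(1))$ and lie in the same $B(1)$-cluster. Each of them contains a member of $\mathcal Y$. This is impossible for small $s$.
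\end{proof}

\section{Proof of Theorem~\ref{thm:crit}}

Let $\chi_\alpha(a)$ be the probability that some chain of loops of $\Lc_\alpha$, each of diameter at most $a$, meets $B(3)$ and has diameter at least $1/2$. Let
\[
G=\{\alpha>0:\ \chi_\alpha(a)\to0\text{ as }a\downarrow0\}.
\]
Small-loop crossings, and the zero--one law for them used below, also appear in \cite{Gao}. The new point is that $G$ contains $\alpha_c$.

\begin{lemma}\label{lem:onearm}
Let $\mathcal M$ be a Poisson process of loops with intensity at most $\alpha'\mu$, and let $a\in(0,1)$. Suppose that, for each $\rho\in[1,R]$, the probability that a chain of loops of $\mathcal M$ with diameters at most $a\rho$ crosses $(0,\rho)$ is at most $1/2$. Then a cluster of $\mathcal M$ crosses $(\Bb(1),B(R))$ with probability at most $CR^{-c}$, where $c$ and $C$ depend only on $a$ and $\alpha'$.
\end{lemma}

\begin{lemma}\label{lem:open}
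If $\alpha\notin G$, then $\alpha>\alpha_c^{(R)}$ for some $R$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
If $\alpha\in G$, then by scaling Lemma~\ref{lem:onearm} applies to $\Lc_\alpha$ with a fixed $a$ and every $R$. So the one-arm probability decays polynomially, and $\alpha\le\alpha_c$. Since $\alpha_c^{(R)}\ge\alpha_c$ for all $R$, Lemma~\ref{lem:open} shows that $\alpha_c\in G$.
\end{proof}

The two lemmas also show that $G=(0,\alpha_c]$ and recover the convergence $\alpha_c^{(R)}\to\alpha_c$.

\begin{proof}[Proof of Lemma~\ref{lem:onearm}]
Let $M$ be a large constant. Put $\rho_j=M^j$ for $1\le j\le n$, where $n$ is maximal with $2\rho_n\le R$. Set
\[
V_j=\Bb(2\rho_j)\setminus B(\rho_j),\qquad W_j=B(M^{1/2}\rho_j)\setminus\Bb(M^{-1/2}\rho_j).
\]
Let $D_j$ be the event that the loops contained in $W_j$ and meeting $V_j$ all have diameter at most $a\rho_j$ and form no chain crossing $(0,\rho_j)$. These events are independent. By Lemma~\ref{lem:mu} a) and the independence of small and large loops, $\Pb[D_j]\ge c_2>0$, where $c_2$ does not depend on $M$.

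Let $n(\ell)$ count the $j$ such that $\ell$ meets $V_j$ and leaves $W_j$. If the crossing occurs, (F2) gives
\[
\sum_{\ell\in\mathcal M}n(\ell)\ge\sum_j1_{D_j}.
\]
A loop with $n(\ell)=1$ crosses one of $2n$ annuli of ratio at least $M^{1/2}/2$. A loop with $n(\ell)=k\ge2$ meets some $V_j$ and leaves $B(\rho_{j+k-1})$. Thus $\mu(n(\ell)=k)\le CnM^{-k/2}$ for all $k\ge1$. For large $M$, this gives $\E\exp\sum_\ell n(\ell)\le e^{c_2n/4}$. Outside an event of probability at most $2e^{-c_2n/8}$, we therefore have $\sum_\ell n(\ell)<c_2n/2<\sum_j1_{D_j}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:open}]
\emph{Step 1: long clusters are dense.} Fix $M>1$. A chain as in the definition of $\chi_\alpha$ crosses one of finitely many annuli of ratio $M$. Since $\alpha\notin G$, the following event has positive probability: for every $a>0$, a chain of loops of diameter at most $a$ crosses $(\Bb(1),B(M))$. It is a tail event for the decomposition of the soup by diameters, so it has probability $1$. By scaling and translation, almost surely every open ball is met by chains of arbitrarily large diameter.

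\emph{Step 2: local uniqueness.} We show that almost surely any two loops $\ell_1,\ell_2\subset B(3)$ lie in the same $B(10)$-cluster. Suppose they do not, and take a rational $\eta\in(0,1)$ smaller than both diameters. Let $A$ be the closure of the $B(10)$-cluster of $\ell_1$. Let $A'$ be the closure of the union of the other $B(10)$-clusters of diameter at least $\eta$. By Step 1, $B(4)\subset A\cup A'$.

Let $F=A\cap A'\cap B(4)$. If $z\in s\Z^3$ is within distance $s$ of $F$ and $s$ is small, then (F2) shows that $\Arm(\Bb(z,2s),B(z,\eta/3))$ occurs. By Theorem~\ref{thm:arm} i), the expected number of $z\in s\Z^3\cap B(5)$ with this property is $o(1/s)$. Fatou's lemma shows that $F$ almost surely has zero one-dimensional Hausdorff measure.

So we can choose $y_1\in\ell_1\setminus F$ and $y_2\in\ell_2\setminus F$, with small balls around them that miss $F$. The projection of $F$ along $y_2-y_1$ has zero area, so a segment missing $F$ joins these two balls. We obtain a connected subset of $B(4)$ that meets $A$ and $A'$, is covered by them, and misses $A\cap A'$. This is a contradiction.

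With positive probability no loop meets $B(10)$ and leaves $B(20)$, and this event is independent of the loops inside $B(20)$. Hence, almost surely, any two loops in $B(3)$ are joined by a chain of loops contained in $B(20)$.

\emph{Step 3: a finite-size criterion.} Call $x\in\Z^3$ open if two conditions hold. First, $B(x,1)$ contains a loop of diameter at least $\eta$. Second, all loops of diameter at least $\eta$ in $B(x,3)$ are joined by chains of loops in $B(x,20)$ of diameter at least $\epsilon$. By Step 2, the probability of being open is as close to $1$ as we wish, if we take first $\eta$ and then $\epsilon<\eta$ small. This probability is continuous in $\alpha$, and the range of dependence is at most $40$. By the domination theorem of \cite{LSS}, the open sites percolate at some $\alpha'<\alpha$. The loops with diameter in $[\epsilon,40]$ then percolate at $\alpha'$. By scaling, $\alpha_c^{(40/\epsilon)}\le\alpha'$.
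\end{proof}

\section{Proof of Theorems~\ref{thm:order} and \ref{thm:arm} ii)}

\emph{From now on $\Lc=\Lc_{\alpha_c}$, $\pi=\pi_{\alpha_c}$ and $\chi=\chi_{\alpha_c}$.} For $\delta\in(0,1]$, let $\Lc'$ be an independent copy of $\Lc_\delta^{\ge1}$. Then $\Lc^+=\Lc\cup\Lc'$ contains a copy of $\Lc_{\alpha_c+\delta}^{\ge1}$. Let $\Lc^+_\rho$ consist of $\Lc$ and the loops of $\Lc'$ of diameter at most $\rho$. We compare its connections with those of $\Lc$.

\begin{defn}
A loop is \emph{$\rho$-long} if it belongs to $\Lc$ and its cluster in $\Lc$ has diameter larger than $\rho$. A point $x$ is \emph{$\rho$-good} if the following hold.
\begin{itemize}
\item[(G1)] Every $B(x,6\rho)$-cluster of $\Lc^+_\rho$ that meets $B(x,\rho)$ and is not contained in $B(x,5\rho)$ contains a $\rho$-long loop.
\item[(G2)] Any two $\rho$-long loops in the same $B(x,9\rho)$-cluster of $\Lc_\rho^+$ are in the same $B(x,10\rho)$-cluster of $\Lc$.
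\end{itemize}
Otherwise $x$ is \emph{$\rho$-bad}. We write $\beta_\delta(\rho)$ for the probability that $0$ is $\rho$-bad.
\end{defn}

For $\rho<1$ we have $\Lc_\rho^+=\Lc$, so $\beta_\delta(\rho)=0$. The main step is the following recursion. Its linear term involves only the unperturbed soup.

\begin{proposition}\label{prop:rec}
For $\epsilon\in(0,1)$ there is $C_*$ such that, for all $K\ge1000$, $\rho>0$ and $\delta\in(0,1]$,
\begin{equation}\label{eq:rec}
\beta_\delta(K\rho)\le C_*K^3\pi(220/K)^{1-\epsilon}\beta_\delta(\rho)+C_*K^6\beta_\delta(\rho)^2+C_*K^3\delta.
\end{equation}
\end{proposition}

\begin{lemma}\label{lem:small}
For $a\le1/100$ and $\rho>0$, the probability that a chain of loops of $\Lc^+$ with diameters at most $a\rho$ crosses $(0,\rho)$ is at most $\chi(a)+C(a)\beta_\delta(a\rho)$.
\end{lemma}

We deduce the theorems first and prove these two statements afterwards.

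\subsection{Deduction of the theorems}

We begin by showing that, for every $\eta>0$,
\begin{equation}\label{eq:stab}
\beta_\delta(\rho)\le C_\eta\,\delta\rho^\eta\qquad\text{for all }\rho>0,\ \delta\in(0,1].
\end{equation}
By Theorem~\ref{thm:arm} i), we can choose $\epsilon$ and then $K$ so that the first coefficient in \eqref{eq:rec} is at most $K^\eta/2$. Whenever $\beta_\delta(\rho)\le1/(2C_*K^6)$, we then have
\[
\beta_\delta(K\rho)\le K^\eta\beta_\delta(\rho)+C_*K^3\delta.
\]
Start from any $\rho_0\in[1/K,1)$. Induction gives $\beta_\delta(K^n\rho_0)\le C\delta K^{n\eta}$ until this bound exceeds $1/(2C_*K^6)$. From that point on it is trivial with a larger constant. This proves \eqref{eq:stab}.

We also need a criterion of Gou\'er\'e \cite{Gouere}. For a translation-invariant Poisson process of loops, let $g(\rho)$ be the probability that a chain crosses $(0,\rho)$. Let $h(\rho)$ be the mean number of loops of diameter at least $\rho$ that meet $\Bb(20\rho)$. There is an absolute constant $C_1$ such that
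\[
g(10\rho)\le C_1g(\rho)^2+h(\rho).
\]
Indeed, suppose there is no such loop and a chain crosses $(0,10\rho)$. Then it crosses $(z,\rho)$ and $(z',\rho)$ for points $z,z'$ in fixed $\rho$-nets of the spheres of radii $12\rho$ and $18\rho$. These two crossings use loops in the disjoint balls $B(z,3\rho)$ and $B(z',3\rho)$, which proves the inequality. It follows that $g(10^n\rho_0)\to0$, and there is no percolation, provided that
\begin{equation}\label{eq:crit}
g(\rho_0)\le\frac1{2C_1},\qquad\sup_{\rho\ge\rho_0}h(\rho)\le\frac1{4C_1},\qquad \lim_{\rho\to\infty}h(\rho)=0.
\end{equation}
Since $\alpha_c\in G$, we can fix $a\le1/100$ with $\chi(a)\le\min\{1/4,1/(8C_1)\}$. This choice does not depend on $\eta$.

\begin{proof}[Proof of Theorem~\ref{thm:order}]
i) Consider the loops with diameter in $[1,R]$ at intensity $\alpha_c+\delta$, and let $\rho_0=R/a$. Then $h(\rho)=0$ for $\rho\ge\rho_0$. By Lemma~\ref{lem:small} and \eqref{eq:stab}, $g(\rho_0)\le\chi(a)+C\delta R^\eta$. So \eqref{eq:crit} holds for $\delta=c_\eta R^{-\eta}$, and $\alpha_c^{(R)}-\alpha_c\ge c_\eta R^{-\eta}$. This difference is bounded above and $\eta$ is arbitrary, so i) follows.

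ii) By Lemma~\ref{lem:small} and \eqref{eq:stab}, the hypothesis of Lemma~\ref{lem:onearm} holds for $\Lc^+$ with $\alpha'=\alpha_c+1$ and $R=c_\eta\delta^{-1/\eta}$. Hence $\theta(\alpha_c+\delta)\le C_\eta\delta^{c/\eta}$, where $c$ does not depend on $\eta$.

iii) Take $\kappa=\delta^k$. By scaling, the mean number of retained loops of diameter at least $a\rho$ meeting $\Bb(20\rho)$ is at most $\varphi(\kappa\rho^2)$, where
\[
\varphi(u)=(\alpha_c+1)\int e^{-u|\ell|}\,1\{\ell\text{ meets }\Bb(20)\text{ and has diameter at least }a\}\,\mu(d\ell).
\]
This function decreases to $0$. Fix $u$ with $\varphi(u)\le1/(8C_1)$, and set $\rho_0=(u/\kappa)^{1/2}$. We have $h(\rho)\le\varphi(\kappa\rho^2)$. Lemma~\ref{lem:small} and \eqref{eq:stab} with $\eta=1/k$ give
\[
g(\rho_0)\le\chi(a)+C\delta^{1/2}+\varphi(u).
\]
So \eqref{eq:crit} holds for small $\delta$, and $\kappa_c(\alpha_c+\delta)\le\delta^k$.
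\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arm} ii)]
Only the lower bound remains. Suppose that $\limsup_{s\downarrow0}\log\pi(s)/\log s>3$. Then we can choose $\epsilon$ and $K$ so that the first coefficient in \eqref{eq:rec} is at most $1/4$. For small $\delta$, induction from $\rho_0\in[1/K,1)$ gives $\beta_\delta(\rho)\le2C_*K^3\delta$ for all $\rho$. By Lemma~\ref{lem:small}, Lemma~\ref{lem:onearm} then applies to $\Lc^+$ for every $R$. So $\theta(\alpha_c+\delta)=0$ for some $\delta>0$, contrary to the definition of $\alpha_c$.
\end{proof}

\subsection{Two properties of good points}

\begin{lemma}\label{lem:red}
Given the loops of $\Lc'$ contained in $B(x,10\rho)$, the event that $x$ is $\rho$-bad is a property of $\Lc$ that is reducible in $B=B(x,12\rho)$.
\end{lemma}

\begin{proof}
We write long for $\rho$-long. Only loops meeting $B(x,9\rho)$ enter the clusters of $\Lc_\rho^+$ in the definition, and those from $\Lc'$ lie in $B(x,10\rho)$. By (F1), a member of $\Lc$ meeting $B(x,9\rho)$ is long exactly when its $B$-cluster in $\Lc$ leaves $B$ or has diameter larger than $\rho$. This proves (R1).

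For (R2), note that any member of $\mathcal Y$, or any piece, that meets $B(x,10\rho)$ has diameter larger than $\rho$. A cluster violating (G1) thus has no member in $\mathcal Y$, and it still violates (G1) after $\mathcal Y$ is deleted.

If (G2) fails, take a shortest chain witnessing this. Its intermediate members are not long, so they are not in $\mathcal Y$. For each end member $\ell$ we keep at most one piece.
\begin{itemize}
\item If $\ell\in\mathcal Y$, keep a piece of $\ell$ containing the adjacent site.
\item If $\ell\notin\mathcal Y$ and $\ell$ stays long after $\mathcal Y$ is deleted, keep nothing.
\item Otherwise, the cluster of $\ell$ in $\Lc\setminus\mathcal Y$ lies in $B(x,10\rho)$ and is met by a member of $\mathcal Y$. Keep a piece that meets this cluster.
\end{itemize}
In the new family the chain survives and both ends are long. No connection has been created, so (G2) still fails.
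\end{proof}

The next lemma replaces a chain of $\Lc_\rho^+$ by a cluster of $\Lc$ that follows it.

\begin{lemma}\label{lem:shadow}
Let $\ell_0,\dots,\ell_n$ be a chain of $\Lc_\rho^+$ that contains a $\rho$-long loop or has diameter larger than $10\rho$. Suppose that each site $y_i$ is at distance less than $\rho$ from a $\rho$-good point $z_i$. Let $W=\bigcup_iB(y_i,11\rho)$. Then there is a $W$-cluster $\mathcal G$ of $\Lc$ that
\begin{itemize}
\item contains every $\rho$-long loop of the chain,
\item comes within $8\rho$ of every point of the chain, and
\item lies in the same $W$-cluster of $\Lc^+_\rho$ as the chain.
\end{itemize}
If $n\ge1$, all loops of $\mathcal G$ meet $W$.
\end{lemma}

\begin{proof}
A loop of $\Lc_\rho^+$ that is not long has diameter at most $\rho$. If $n=0$, then $\ell_0$ is long and we take $\mathcal G=\{\ell_0\}$.

Let $n\ge1$, and let $\mathcal D_i$ be the $B(z_i,6\rho)$-cluster of $\Lc^+_\rho$ containing $\ell_{i-1}$ and $\ell_i$. We claim that it contains a long loop $g_i$. If $\mathcal D_i$ leaves $B(z_i,5\rho)$, this is (G1). Otherwise $\mathcal D_i$ contains the whole chain by (F1). The chain then has diameter at most $10\rho$, so it has a long loop by assumption.

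By (G2) at $z_i$, whichever of $\ell_{i-1},\ell_i$ is long lies in the same $W$-cluster of $\Lc$ as $g_i$. If $1\le i<n$ and $\ell_i$ is long, this joins $g_i$ to $g_{i+1}$. If $\ell_i$ is not long, then $|z_i-z_{i+1}|<3\rho$. In that case $g_i$ and $g_{i+1}$ lie in the same $B(z_i,9\rho)$-cluster of $\Lc_\rho^+$, and (G2) joins them again.

Let $\mathcal G$ be the $W$-cluster of $\Lc$ containing all the $g_i$. Each $g_i$ comes within $7\rho$ of $y_i$, and each point of a loop of the chain that is not long is within $\rho$ of a site. The stated properties follow.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rec}}

Let $R=K\rho$ and $\mathcal Z=\rho\Z^3\cap B(10R)$. Consider three events:
\begin{itemize}
\item[1)] a loop of $\Lc'$ with diameter in $(\rho,R]$ meets $B(10R)$;
\item[2)] two points of $\mathcal Z$ at distance more than $100\rho$ are $\rho$-bad;
\item[3)] some $z\in\mathcal Z$ is $\rho$-bad, and $\Arm(\Bb(z,110\rho),B(z,R/2))$ occurs for $\Lc$.
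\end{itemize}
By Lemma~\ref{lem:mu} a), the first has probability at most $CK^3\delta$. By Lemmas~\ref{lem:red} and \ref{lem:decouple} with $r=12\rho$, the other two have probabilities at most $CK^6\beta_\delta(\rho)^2$ and $CK^3\pi(220/K)^{1-\epsilon}\beta_\delta(\rho)$. It remains to show that $0$ is $R$-good when none of the three events occurs.

In that case, all loops of $\Lc_R^+$ meeting $B(10R)$ belong to $\Lc^+_\rho$. If $\mathcal Z$ has a $\rho$-bad point $z$, set $D=B(z,101\rho)$. Otherwise set $D=\emptyset$. Every point of $B(9R)\setminus D$ is at distance less than $\rho$ from a $\rho$-good point of $\mathcal Z$. So Lemma~\ref{lem:shadow} is available for chains with sites in this set.

\emph{Verification of (G1).} By (F2), a cluster as in (G1) at scale $R$ contains a chain with sites in $B(5R)$ and diameter at least $4R$. If some sites lie in $D$, consider the part of the chain before the first such site and the part after the last. In all cases we obtain a subchain with no site in $D$ and with diameter at least $2R-101\rho$. Lemma~\ref{lem:shadow} gives a connected family $\mathcal G\subset\Lc$ of diameter at least $2R-117\rho>R$. Its loops are $R$-long. Since $W\subset B(6R)$, they belong to the given cluster.

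\emph{Verification of (G2).} Let two $R$-long loops $\ell,\ell'$ be joined by a chain of $\Lc_R^+$ with sites in $B(9R)$. If no site lies in $D$, Lemma~\ref{lem:shadow} joins them in $\Lc$ with sites in $B(10R)$.

Otherwise, apply the lemma to the part before the first site in $D$ and to the part after the last. We get loops $g,g'\in\Lc$ that meet $\Bb(z,110\rho)$ and lie in the $B(10R)$-clusters of $\ell$ and $\ell'$ in $\Lc$, respectively. Both are $R$-long. By (F1), their $B(z,R/2)$-clusters in $\Lc$ leave $B(z,R/2)$. If these two clusters were distinct, (F2) would show that event 3) occurs. So they coincide. Finally, $|z|\le9R+101\rho$ gives $B(z,R/2)\subset B(10R)$. Hence $\ell$ and $\ell'$ lie in the same $B(10R)$-cluster of $\Lc$.\qed

\subsection{Proof of Lemma~\ref{lem:small}}

Let $E$ be the crossing event in the statement. Let $\Gamma$ be the event that a chain of loops of $\Lc$ with diameters at most $a\rho$ meets $B(3\rho)$ and has diameter at least $\rho/2$. Then $\Pb[\Gamma]=\chi(a)$. Let $H$ be the event that no loop of $\Lc$ of diameter larger than $a\rho$ meets $B(3\rho)$. It has probability at least $c(a)>0$, and it is independent of $E$ and of $\Gamma$.

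Suppose that $E$ and $H$ occur and that all points of $a\rho\Z^3\cap B(3\rho)$ are $a\rho$-good. By (F2), we may take the sites of the crossing chain in $B(2\rho)$. Lemma~\ref{lem:shadow} at scale $a\rho$ gives a connected family of loops of $\Lc$, all meeting $B(3\rho)$, with diameter at least $\rho-16a\rho>\rho/2$. On $H$ these loops have diameter at most $a\rho$, so $\Gamma$ occurs. Therefore
\[
\Pb[E]\,\Pb[H]\le\Pb[\Gamma]\,\Pb[H]+Ca^{-3}\beta_\delta(a\rho).
\]
Dividing by $\Pb[H]$ proves the lemma.\qed

\end{document}
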